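\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rek}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\hf}{\tfrac12}
\newcommand{\ochi}{\overline\chi}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The sixth moment at almost all prime levels]{The Sixth Moment and the Ratios Conjecture for Newforms of Almost All Prime Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67 (primary), 11M41, 11M50, 11N35 (secondary)}
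\keywords{Cuspidal newforms, moments of $L$-functions, Ratios Conjecture, large sieve}

\begin{abstract}
We study the $L$-functions of cuspidal newforms of fixed even weight, prime level $N$ and trivial nebentypus. Asymptotic formulas for the moments of their central values were known up to the fourth. We prove unconditionally that, for almost all primes $N$, the harmonically weighted fifth and sixth moments satisfy the conjectured asymptotics. For the fifth moment we save a power of $N$, and for the sixth we obtain the first three terms of the predicted polynomial in $\log N$. It follows that for almost all primes $N$ every newform of level $N$ satisfies the Weyl-type bound $L(1/2,f)\ll N^{1/6}(\log N)^3$. Under GRH we also prove the asymptotic predicted by the Ratios Conjecture, with a power saving at almost all prime levels, for five $L$-functions in the numerator and any number in the denominator, the latter at a fixed distance from the critical line.
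\end{abstract}

\maketitle

\section{Introduction}

Much of what we would like to know about the values and zeros of a family of $L$-functions is encoded in averages of products and quotients of its members. Building on the random matrix model of Keating and Snaith \cite{KeSn}, Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predicted all integral moments, lower order terms included. The Ratios Conjecture of Conrey, Farmer and Zirnbauer \cite{CFZ} extends this to quotients, and contains the moment conjecture as the case of an empty denominator.

Miller \cite{Mil} tested the Ratios Conjecture on the basic orthogonal family, the newforms of weight $k$ and prime level $N$. He compared one of its consequences, a formula for the 1-level density, with what the methods of Iwaniec, Luo and Sarnak \cite{ILS} prove, and found agreement up to a power of $N$; see also \cite{MM}. Here we are concerned with the conjectured averages themselves. (For cases of the conjecture in quadratic families, see \cite{BFK,Ce}.)

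Even with no denominators, asymptotics at the central point are known in this family only for up to four factors. Duke, Friedlander and Iwaniec \cite{DFI} bounded the fourth moment, and Kowalski, Michel and VanderKam \cite{KMV} evaluated it in 2000. For the fifth moment K{\i}ral and Young \cite{KY} and Blomer and Khan \cite{BK} proved upper bounds, which exceed the predicted size by $N^{7/64+\epsilon}$. For the sixth we know of no published bound within $N^\epsilon$ of the prediction. Sixth moments have been evaluated in unitary families whose size is about the square of the conductor \cite{CIS,CL}, but ours has only about $N$ members of conductor $N$.

We prove the conjectured fifth and sixth moment asymptotics at every prime level outside a set of relative density zero.

\subsection{Notation}

Fix an even integer $k\ge2$. The letter $N$ always denotes a prime, $Q$ is large, $N\sim Q$ means $Q<N\le 2Q$, and $\LL=\log Q$. Let $H_k^*(N)$ be the set of normalized newforms of weight $k$, level $N$ and trivial nebentypus, and let $L(s,f)=\sum\lambda_f(n)n^{-s}$. Set
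\[
G_N(z)=\Big(\frac{\sqrt N}{2\pi}\Big)^{z}\,\frac{\Gamma(k/2+z)}{\Gamma(k/2)},\qquad X_N(z)=\frac{G_N(-z)}{G_N(z)}.
\]
The functional equation is
\begin{equation}\label{eq:fe}
G_N(z)L(\hf+z,f)=\epsilon_f\,G_N(-z)L(\hf-z,f),\qquad \epsilon_f=-i^k\sqrt N\lambda_f(N)=\pm1 .
\end{equation}
We write $S(a,b;c)$ for the Kloosterman sum, $\tau(\chi)$ for the Gauss sum and $d_j(n)$ for the $j$-fold divisor function. A star restricts a sum to primitive characters, including the character modulo $1$. If $a$ is a vector and $s$ a number, then $a+s$ is obtained by adding $s$ to every coordinate. GRH means the Riemann Hypothesis for $\zeta(s)$, all Dirichlet $L$-functions and all $L(s,f)$. Implied constants may depend on $k$ and on the fixed parameters $m,C,\delta,\epsilon$ below.

\subsection{Weights}

We use the Petersson weights $\omega_f=\Gamma(k-1)(4\pi)^{1-k}/(f,f)_N$. They satisfy
\begin{equation}\label{eq:weights}
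\sum_{f\in H_k^*(N)}\omega_f=1+O\Big(\frac1N\Big),\qquad \omega_f\asymp\frac1{N\,L(1,\operatorname{sym}^2f)}\gg\frac1{N(\log N)^3};
\end{equation}
see \cite[\S2]{ILS}. For $\alpha\in\mathbb C^r$ and $\gamma\in\mathbb C^m$ put
\begin{equation}\label{eq:R}
R_N(\alpha;\gamma)=\sum_{f\in H_k^*(N)}\omega_f\,\frac{\prod_{j=1}^rL(\hf+\alpha_j,f)}{\prod_{l=1}^mL(\hf+\gamma_l,f)}.
\end{equation}
Let $M_N(\alpha;\gamma)$ be the main term predicted by the Ratios Conjecture; it is written out in \eqref{eq:M}. We omit $\gamma$ when $m=0$. In that case $M_N(0,\dots,0)=P_r(\log N)$, where $P_r$ is the moment polynomial of \cite{CFKRS}. It has degree $r(r-1)/2$, and its leading coefficient is
\[
2^{r-1}\prod_{j=1}^{r-1}\frac{j!}{(2j)!}\cdot\prod_p\Big(1-\frac1p\Big)^{r(r-1)/2}\frac2\pi\int_0^\pi\Big(1-\frac{2\cos\theta}{\sqrt p}+\frac1p\Big)^{-r}\sin^2\theta\,d\theta\ >\ 0 .
\]

\subsection{Main results}

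Our first theorem assumes no unproved hypothesis.

\begin{thm}\label{thm:main}
Let $2\le r\le 6$ and $C\ge1$. Then
\[
\sum_{N\sim Q}\ \max_{|\alpha_1|,\dots,|\alpha_r|\le C/\log Q}\big|R_N(\alpha)-M_N(\alpha)\big|^2\ \ll\ Q^{(r-1)/5}(\log Q)^{24}.
\]
\end{thm}

The new cases are $r=5$ and $r=6$. Note that $P_6$ has degree $15$.

\begin{cor}\label{cor:moments}
Let $\epsilon>0$.
\begin{itemize}
\item \emph{(Sixth moment)} For all but $O(Q/(\log Q)^{1+\epsilon})$ primes $N\sim Q$,
\[
\sum_{f\in H_k^*(N)}\omega_fL(\hf,f)^6=P_6(\log N)+O\big((\log N)^{25/2+\epsilon}\big).
\]
\item \emph{(Fifth moment)} For all but $O(Q^{1-\epsilon})$ primes $N\sim Q$,
\[
\sum_{f\in H_k^*(N)}\omega_fL(\hf,f)^5=P_5(\log N)+O\big(N^{-1/10+\epsilon}\big).
\]
\end{itemize}
\end{cor}

\begin{cor}\label{cor:weyl}
For all but $O(Q/(\log Q)^6)$ primes $N\sim Q$, every $f\in H_k^*(N)$ satisfies
\[
L(\hf,f)\ll N^{1/6}(\log N)^3 .
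\]
\end{cor}

For comparison, the exponents obtained for all prime levels in \cite{KY,BK} are larger than $1/5$. Under GRH we can include denominators.

\begin{thm}\label{thm:ratios}
Assume GRH. Let $2\le r\le5$, $m\ge1$, $C\ge1$ and $0<\delta<1/4$. Then
\[
\sum_{N\sim Q}\max_{\alpha,\gamma}\big|R_N(\alpha;\gamma)-M_N(\alpha;\gamma)\big|^2\ll Q^{1-\delta/9},
\]
where the maximum is over $|\alpha_j|\le C/\log Q$, $\delta\le\Re\gamma_l\le1/4$ and $|\Im\gamma_l|\le C$. In particular, $R_N=M_N+O(N^{-\delta/27})$ throughout this range for all but $O(Q^{1-\delta/27})$ primes $N\sim Q$.
\end{thm}

\begin{rek}
These results fall short of the full conjecture. We do not remove the exceptional levels or the weights, we do not reach the conjectured error $N^{-1/2+\epsilon}$, and the denominators must stay at a fixed distance from the critical line.
\end{rek}

\begin{rek}
We sketch the proof for the sixth moment. Odd forms vanish at the center, so $L(\hf,f)^6=\epsilon_fL(\hf,f)^6$. The approximate functional equation therefore reduces the \emph{whole} moment to averages of $\epsilon_f\lambda_f(n)$ with $n$ up to about $N^3$. The Kloosterman sums attached to these averages have moduli of size $\sqrt{n/N}\le N$, and these moduli are not multiples of the level. Expanding in Dirichlet characters gives, very roughly,
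\[
\sum_f\omega_fL(\hf,f)^6\approx P_6(\log N)+\frac1{\sqrt N}\sum_{q\le Q}\ \sumstar_{\chi\bmod q}\chi(N)\frac{\tau(\chi)^2}{q\varphi(q)}L(\hf,\ochi)^6 .
\]
The arithmetic of the level now enters only through $\chi(N)$. Sum the last term against arbitrary coefficients $c_N$. The product $(\sum_N\overline{c_N}\,\ochi(N))L(\hf,\ochi)^6$ splits into two Dirichlet polynomials of length $Q^2$. This is just what the large sieve can handle, and it loses fewer logarithms than the main term contains.

The ingredients are classical. Expanding these Kloosterman sums in characters, with a main term coming from the principal character, goes back to \cite{ILS} and \cite{HM}. The length $N^3$ also appears as the limit in the level-averaged 1-level density of Chandee, Li and Milinovich \cite{CLM}. A dual moment of Dirichlet $L$-functions with Gauss sums is mentioned in \cite[\S2]{KY}, where it is noted that for a single level it recovers only convexity. Our use of the large sieve follows Huxley's bound for the eighth moment \cite{Hu}.
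\end{rek}

In \S\ref{sec:recipe} we state the prediction and its symmetries. In \S\ref{sec:dual} we pass from newforms to Dirichlet characters, and in \S\ref{sec:meansq} we bound the resulting error in mean square. The theorems are deduced in \S\ref{sec:proofs}. Two appendices contain the version of the Petersson formula and the mean value estimate that we need.

\section{The prediction of the Ratios Conjecture}\label{sec:recipe}

From now on $2\le r\le6$, and GRH is assumed if and only if $m\ge1$.

\subsection{The main term}

Write $\langle F\rangle=\frac2\pi\int_0^\pi F(\theta)\sin^2\theta\,d\theta$ for the Sato--Tate average. For a prime $p$ put $x_j=p^{-1/2-\alpha_j}$, $y_l=p^{-1/2-\gamma_l}$ and
\begin{equation}\label{eq:Fp}
F_p(\theta)=\frac{\prod_l(1-2y_l\cos\theta+y_l^2)}{\prod_j(1-2x_j\cos\theta+x_j^2)},\qquad Z_p(\alpha;\gamma)=\langle F_p\rangle .
\end{equation}
The symmetry $\theta\mapsto\pi-\theta$ shows that $Z_p$ has no terms of odd degree in the $x_j,y_l$. Hence
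\[
Z_p=1+\sum_{j<j'}x_jx_{j'}+\sum_{l\le l'}y_ly_{l'}-\sum_{j,l}x_jy_l+(\text{terms of degree at least }4).
\]
The product $\prod_pZ_p$ therefore continues meromorphically as
\begin{equation}\label{eq:Z}
Z(\alpha;\gamma)=A(\alpha;\gamma)\,\frac{\prod_{j<j'}\zeta(1+\alpha_j+\alpha_{j'})\prod_{l\le l'}\zeta(1+\gamma_l+\gamma_{l'})}{\prod_{j,l}\zeta(1+\alpha_j+\gamma_l)}.
\end{equation}
Here $A$ is an Euler product that converges absolutely and is bounded when all real parts are at least $-1/4+\epsilon$.

For $J\subset\{1,\dots,r\}$ let $\alpha^J$ be $\alpha$ with the signs of the coordinates in $J$ reversed. Define
\begin{equation}\label{eq:M}
M_N^\pm(\alpha;\gamma)=\sum_{(-1)^{|J|}=\pm1}Z(\alpha^J;\gamma)\prod_{j\in J}X_N(\alpha_j),\qquad M_N=M_N^+ .
\end{equation}
Let $R_N^+=R_N$, and let $R_N^-$ be the sum \eqref{eq:R} with $\omega_f$ replaced by $\omega_f\epsilon_f$. The recipe of \cite{CFKRS,CFZ} predicts $R_N^\pm\approx M_N^\pm$. For $r=m=1$ the same definition gives $M_N=\prod_p(1-p^{-1-\alpha-\gamma}+p^{-1-2\gamma})$, the leading term found in \cite{Mil}.

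\subsection{Symmetries}

Put
\[
\Delta_N^\pm(\alpha;\gamma)=\big(R_N^\pm(\alpha;\gamma)-M_N^\pm(\alpha;\gamma)\big)\prod_jG_N(\alpha_j).
\]

\begin{lem}\label{lem:sym}
The functions $\Delta_N^\pm$ are holomorphic for $|\Re\alpha_j|<1/4$ and $\Re\gamma_l>0$, and grow at most polynomially when the real parts stay in a compact set. Reversing the sign of one $\alpha_j$ interchanges $\Delta_N^+$ and $\Delta_N^-$.
\end{lem}

\begin{proof}
For the part involving $R_N^\pm$ this follows from \eqref{eq:fe}, together with GRH if there are denominators. The other part is
\[
\sum_{(-1)^{|J|}=\pm1}Z(\alpha^J;\gamma)\prod_jG_N(\alpha_j^J),
\]
which visibly has the stated symmetry. By \eqref{eq:Z} its only possible singularities are simple poles along the hyperplanes $\alpha_j=\pm\alpha_{j'}$. It is invariant under permutations and under even sign changes of the $\alpha_j$, hence under the reflection in each of these hyperplanes. The residues therefore vanish. Polynomial growth holds term by term at a fixed distance from the hyperplanes, and elsewhere by Cauchy's formula.
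\end{proof}

We use the approximate functional equation in the following form. If $F$ is holomorphic and of polynomial growth on $|\Re s|\le\eta$, the residue theorem gives
\begin{equation}\label{eq:afe}
F(0)=\frac1{2\pi i}\int_{(\eta)}\big(F(s)+F(-s)\big)e^{s^2}\frac{ds}s .
\end{equation}
By Lemma \ref{lem:sym} we can apply this directly to $\Delta_N^\pm$, so we never need to compute the polynomials $P_r$.

\section{From newforms to Dirichlet characters}\label{sec:dual}

In this section and the next we fix $C\ge1$ and $\delta>0$, and consider shifts $a\in\mathbb C^r$, $b\in\mathbb C^m$ with
\begin{equation}\label{eq:adm}
|\Re a_j|\le C/\LL,\qquad |a_j-a_{j'}|\ge1/\LL\quad(j\ne j'),\qquad \delta\le\Re b_l\le1 .
\end{equation}
Put $V=2+\sum|\Im a_j|+\sum|\Im b_l|$. Let $1\le\kappa\le3$, and let $\Psi$ be holomorphic on $1/5\le\Re s\le2$ with $|\Psi(s)|\le e^{-|\Im s|}$. None of these data depends on $N$. For $N\sim Q$ we study
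\begin{equation}\label{eq:I}
I_N=\frac1{2\pi i}\int_{(1/5)}\Psi(s)N^{\kappa s}\,(R_N^--M_N^-)(a+s;b+s)\,ds .
\end{equation}

\subsection{Local factors}

We use the notation of \eqref{eq:Fp} with $(\alpha;\gamma)=(a+s;b+s)$. The functions $U_\nu(\theta)=\sin((\nu+1)\theta)/\sin\theta$ are orthonormal for the Sato--Tate measure. Put $\beta_p(\nu)=\langle F_pU_\nu\rangle$. For a Dirichlet character $\chi$ define
\begin{equation}\label{eq:Dp}
\begin{split}
\Phi_p&=\sum_{\nu\ge0}\beta_p(\nu)\big(\ochi(p)p^{-u}\big)^\nu,\\
\DD_p(s,u,\chi)&=\Phi_p-\chi(p)^2p^{2u-1}\Big(\Phi_p-\beta_p(0)-\frac{\beta_p(0)}{p-1}\Big).
\end{split}
\end{equation}
Let $\Omega$ be the region $1/5\le\Re s\le2$, $\Re u\le1/3$, $\Re(s+u)\ge0$, and write
\[
\mathbf L(w,\chi)=\frac{\prod_jL(\hf+a_j+w,\ochi)}{\prod_lL(\hf+b_l+w,\ochi)} .
\]

\begin{lem}\label{lem:euler}
On $\Omega$, the function $\DD_p$ equals the Euler factor at $p$ of $\mathbf L(s+u,\chi)$ times $1+O(p^{-5/4})$. Thus $\prod_p\DD_p$ continues to $\Omega$ as
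\[
\mathbf L(s+u,\chi)\,H_\chi(s,u),
\]
where $H_\chi$ is holomorphic and $H_\chi\ll1$ uniformly in $\chi,a,b$.
\end{lem}

\begin{proof}
Let $\xi=p^{-1/2-\Re s+C/\LL}$, which bounds every $|x_j|$ and $|y_l|$. Write
\[
E(Y)=\frac{\prod_l(1-y_lY)}{\prod_j(1-x_jY)}=\sum_{\nu\ge0}e_\nu Y^\nu,\qquad |e_\nu|\le(\nu+1)^{r+m}\xi^\nu .
\]
Then $F_p(\theta)=E(e^{i\theta})E(e^{-i\theta})$. Now $\beta_p(\nu)$ is the coefficient of $e^{i\nu\theta}$ in $F_p$ minus that of $e^{i(\nu+2)\theta}$, so
\begin{equation}\label{eq:beta}
\beta_p(\nu)=\sum_{n\ge0}e_n(e_{\nu+n}-e_{\nu+n+2})=e_\nu+O\big((\nu+1)^{r+m}\xi^{\nu+2}\big).
\end{equation}
Take $Y=\ochi(p)p^{-u}$. On $\Omega$ we have $\xi|Y|\le p^{-1/2+C/\LL}\le3/4$. Hence $|E(Y)|\asymp1$, $\Phi_p=E(Y)+O(\xi^2)$ and $\Phi_p-\beta_p(0)\ll\xi|Y|$. It follows that
\[
\DD_p-E(Y)\ll\xi^2+\xi p^{\Re u-1}+p^{2\Re u-2}\ll p^{-5/4}.
\]
Finally, $E(Y)$ is the Euler factor of $\mathbf L(s+u,\chi)$.
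\end{proof}

For the trivial character, $\mathbf L(w,1)$ has simple poles at $w=1/2-a_j$. The next lemma shows that they produce exactly the terms of \eqref{eq:M} with $|J|=1$.

\begin{lem}\label{lem:res}
If $\Re s=1/5$, then
\[
H_1(s,\hf-a_j-s)\operatorname*{Res}_{w=1/2-a_j}\mathbf L(w,1)=Z\big((a+s)^{\{j\}};b+s\big).
\]
\end{lem}

\begin{proof}
Put $u=1/2-a_j-s$, $x=x_j$, $Y=p^{-u}$ and $\lambda=2\cos\theta$. Then $xY=1/p$, $p^{2u-1}=x/Y$ and $|Y|<1$. Since $\sum U_\nu Y^\nu=(1-\lambda Y+Y^2)^{-1}$, definition \eqref{eq:Dp} gives
\[
\Big(1-\frac1p\Big)\DD_p=\Big\langle F_p\cdot\Big(\frac{(1-xY)(1-x/Y)}{1-\lambda Y+Y^2}+\frac xY\Big)\Big\rangle=\Big\langle F_p\cdot\frac{1-\lambda x+x^2}{1-\lambda Y+Y^2}\Big\rangle .
\]
The right side is $Z_p((a+s)^{\{j\}};b+s)$. Thus both sides of the claimed identity equal
\[
\frac{\prod_{j'\ne j}\zeta(1+a_{j'}-a_j)}{\prod_l\zeta(1+b_l-a_j)}\ \prod_p\bigg(Z_p\big((a+s)^{\{j\}};b+s\big)\frac{\prod_{j'\ne j}(1-p^{-1-a_{j'}+a_j})}{\prod_l(1-p^{-1-b_l+a_j})}\bigg),
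\]
because the remaining zeta factors in \eqref{eq:Z} have absolutely convergent Euler products here.
\end{proof}

\subsection{The dual moment}

Let $\sigma=1/2-1/\LL$ and $g(u)=\Gamma(\frac{k-1}2+u)/\Gamma(\frac{k+1}2-u)$. Mellin inversion and Stirling's formula give
\begin{align}
J_{k-1}(2x)&=\frac1{2\pi i}\int_{(-\sigma)}g(u)x^{-2u}\,du,\label{eq:J}\\
g(u)&\ll\LL\,(1+|\Im u|)^{2\Re u-1}\qquad(-\sigma\le\Re u\le1/3).\label{eq:g}
\end{align}
The factor $\LL$ accounts for the pole at $u=-1/2$ when $k=2$. For real $t$ and $1/5\le\eta\le\sigma$ put
\begin{equation}\label{eq:W}
W_N(t,\chi)=\frac1{2\pi i}\int_{(\eta)}\Psi(s)N^{(\kappa-1)s+it}\Big(\frac q{2\pi}\Big)^{2it-2s}g(it-s)\frac{H_\chi(s,it-s)}{\DD_N(s,it-s,\chi)}\,ds,
\end{equation}
where $q$ is the conductor of $\chi$. Here $\DD_N$ is the local factor at $p=N$, and it is $1+O(N^{-1/2})$ by Lemma \ref{lem:euler}. The integrand is therefore holomorphic, and $W_N$ does not depend on $\eta$.

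\begin{prop}\label{prop:dual}
We have $I_N=\EE_N+O\big(V^{O(1)}N^{(\kappa-3)/5}\LL^{12}\big)$, where
\[
\EE_N=\frac1{\sqrt N}\sum_{q\le Q^{21}}\ \sumstar_{\chi\bmod q}\chi(N)\frac{\tau(\chi)^2}{q\varphi(q)}\int_{-\infty}^\infty\mathbf L(it,\chi)W_N(t,\chi)\,dt .
\]
\end{prop}

\begin{proof}
Let $I_N'$ be the part of \eqref{eq:I} coming from $R_N^-$.

\emph{Step 1: the Petersson formula.} Move the contour to $\Re s=1/2+(C+1)/\LL$. On this line Deligne's bound shows that the quotient of $L$-functions in \eqref{eq:R} is $O(\LL^{12})$. This holds for newforms of level $N$ or $1$, with or without the Euler factor at $N$. For level $N$ that factor is $1+O(N^{-3/2})$, so we may delete it at a cost of $O(N^{(\kappa-3)/2}\LL^{12})$.

For $p\ne N$ we have $\lambda_f(p^\nu)=U_\nu(\theta)$, where $\lambda_f(p)=2\cos\theta$. The remaining Euler product is therefore
\[
\sum_{(n,N)=1}B_s(n)\lambda_f(n),\qquad B_s(n)=\prod_{p\ne N}\beta_p(v_p(n)).
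\]
Apply Lemma \ref{lem:pet}. The forms of level $1$ again contribute $O(N^{(\kappa-3)/2}\LL^{12})$. Moving the contour once more gives
\begin{equation}\label{eq:step1}
I_N'=\frac1{2\pi i}\int_{(2)}\Psi(s)N^{\kappa s}\sum_{(n,N)=1}B_s(n)\KK_N(n)\,ds+O\big(N^{(\kappa-3)/2}\LL^{12}\big),
\end{equation}
with $\KK_N(n)$ as in \eqref{eq:K}. On this line $B_s(n)\ll n^{-12/5}$ by \eqref{eq:beta}.

\emph{Step 2: expansion in characters.} Regard $S(n,y;c)$ as a function of the unit $y\bmod c$. For a character $\psi\bmod c$, the coefficient of $\overline\psi(y)$ in its Fourier expansion is
\[
\frac{\tau(\psi)}{\varphi(c)}\sum_{x\bmod c}\psi(x)e^{2\pi inx/c}.
\]
Suppose $\psi$ is induced by the primitive character $\chi\bmod q$, and write $c=qh$. Then $\tau(\psi)=\mu(h)\chi(h)\tau(\chi)$, which vanishes unless $(h,q)=1$. When $(h,q)=1$, the sum over $x$ is $\chi(h)\ochi(n)\tau(\chi)S(n,0;h)$ by the Chinese remainder theorem. Hence, for $(c,N)=1$,
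\begin{equation}\label{eq:chars}
S(n,\overline N;c)=\sum_{qh=c}\ \sumstar_{\chi\bmod q}\frac{\chi(N)\tau(\chi)^2\ochi(n)}{\varphi(q)}\cdot\frac{\mu(h)\chi(h)^2S(n,0;h)}{\varphi(h)} .
\end{equation}

We may discard the terms with $q>Q^{21}$. Indeed, for $c'\mid c$ the terms with $q\mid c'$ add up to the average of $S(n,y;c)$ over the units $y\equiv\overline N\bmod c'$. By Weil's bound this is at most $d_2(c)\sqrt c$ in absolute value. By M\"obius inversion, the terms with $q>Q^{21}$ add up to at most $d_2(c)^3\sqrt c$. As $J_{k-1}(x)\ll x$, their contribution to $\KK_N(n)$ is
\[
\ll\sqrt n\sum_{c>Q^{21}}d_2(c)^3c^{-3/2}\ll\sqrt n\,Q^{-7},
\]
and their contribution to \eqref{eq:step1} is $O(1/Q)$.

Insert \eqref{eq:J} in the remaining terms. Everything converges absolutely, and the condition $(q,N)=1$ is enforced by $\chi(N)$. Since $S(n,0;p)$ is $p-1$ if $p\mid n$ and $-1$ otherwise, the sums over $n$ and $h$ give
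\[
\sum_{(nh,N)=1}\frac{B_s(n)\ochi(n)}{n^u}\cdot\frac{\mu(h)\chi(h)^2S(n,0;h)h^{2u-1}}{\varphi(h)}=\prod_{p\ne N}\DD_p(s,u,\chi).
\]
By Lemma \ref{lem:euler}, the character $\chi\bmod q$ thus contributes $\chi(N)\tau(\chi)^2/(q\varphi(q))$ times
\begin{equation}\label{eq:double}
\frac{2\pi}{\sqrt N}\frac1{(2\pi i)^2}\int_{(-\sigma)}\int_{(2)}\Psi(s)N^{\kappa s}g(u)\Big(\frac{Nq^2}{4\pi^2}\Big)^u\,\mathbf L(s+u,\chi)\frac{H_\chi(s,u)}{\DD_N(s,u,\chi)}\,ds\,du .
\end{equation}

\emph{Step 3: shifting contours.} For each $u$, move the inner integral to $\Re s=\sigma$. The new double integral converges absolutely. This follows from \eqref{eq:g}, because for fixed $\chi$ Lemma \ref{lem:mean} and \eqref{eq:Lbound} below give $\int_{-T}^T|\mathbf L(it,\chi)|\,dt\ll_{Q,V}T^{7/4}$. Substituting $u=it-s$ and summing over $\chi$, we obtain $\EE_N$.

We cross poles only when $q=1$, at $s=1/2-a_j-u$. In the integral of the $j$-th residue, take $s$ as the variable and move it to $\Re s=1/5$. The point $(s,u)$ stays in $\Omega$ and $\Re u\ge-\sigma$, so no further poles are met. For $u=1/2-a_j-s$ we have
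\[
\frac{2\pi}{\sqrt N}\,g(u)\Big(\frac N{4\pi^2}\Big)^u=X_N(a_j+s),
\]
and $\DD_N=1+O(1/N)$ by Lemma \ref{lem:euler}. By Lemma \ref{lem:res} the $j$-th residue therefore contributes
\begin{equation}\label{eq:oneswap}
\frac1{2\pi i}\int_{(1/5)}\Psi(s)N^{\kappa s}X_N(a_j+s)Z\big((a+s)^{\{j\}};b+s\big)\big(1+O(1/N)\big)\,ds .
\end{equation}

\emph{Step 4: comparison with $M_N^-$.} On $\Re s=1/5$ we have $X_N(a_j+s)\ll N^{-1/5}$. In $Z((a+s)^J;b+s)$, the only zeta factors near a pole are the $\zeta(1-a_j+a_{j'})$ with $j\in J$ and $j'\notin J$. There are at most nine of them, and each is $O(V\LL)$ by \eqref{eq:adm}. The zeta factors in the denominator have real part at least $1+\delta/2$. So the term of $M_N^-(a+s;b+s)$ indexed by $J$ is
\[
\ll N^{-|J|/5}\LL^9(V+|s|)^{O(1)} .
\]
Consequently the terms with $|J|\ge3$ contribute $O(V^{O(1)}N^{(\kappa-3)/5}\LL^9)$ to \eqref{eq:I}, and so does the error in \eqref{eq:oneswap}. The terms with $|J|=1$ cancel the main terms of \eqref{eq:oneswap}.
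\end{proof}

\section{The mean square over the level}\label{sec:meansq}

\begin{prop}\label{prop:ms}
If $m=0$, then
\[
\sum_{N\sim Q}|I_N|^2\ll V^{O(1)}Q^{1-2(3-\kappa)/5}\LL^{24}.
\]
If $m\ge1$, the same bound holds with $\LL^{24}$ replaced by $Q^\epsilon$.
\end{prop}

\begin{proof}
Put $D=Q^{(\kappa-1)/2}$, so that $1\le D\le Q^{1-2(3-\kappa)/5}\le Q$. Suppose first that $m=0$. By Proposition \ref{prop:dual} it suffices to show that
\begin{equation}\label{eq:goal}
\Big|\sum_{N\sim Q}c_N\EE_N\Big|\ll V^{O(1)}D^{1/2}\LL^{12}\,\|c\|
\end{equation}
for all complex $c_N$, where $\|c\|^2=\sum|c_N|^2$; we then take $c_N=\overline{\EE_N}$.

Split $\EE_N$ into blocks $K\le q<2K$, $T\le1+|t|<2T$, where $K,T\ge1$ are powers of $2$ and $K\le Q^{21}$. In \eqref{eq:W} choose
\[
\eta=1/5\quad\text{if }KT\le D,\qquad\eta=\sigma\quad\text{if }KT>D .
\]
Bring the sum over $N$ inside. As $\DD_N^{-1}=1+O(N^{-1/2})$ and $\sum|c_N|N^{-1/2}\ll\|c\|$, we have
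\[
\sum_{N\sim Q}c_N\chi(N)N^{(\kappa-1)s-1/2+it}\,\DD_N^{-1}\ll D^{2\eta}Q^{-1/2}\big(|\CC(\chi,t)|+\|c\|\big),
\]
where
\[
\CC(\chi,t)=\sum_{N\sim Q}c_N(N/Q)^{(\kappa-1)s-1/2}\chi(N)N^{it}.
\]
For fixed $s$, the coefficients of $\CC$ are independent of $\chi$ and $t$ and have size $\asymp|c_N|$. For the other factors we use $H_\chi\ll1$, $|\tau(\chi)|^2=q$ and, by \eqref{eq:g},
\[
g(it-s)\ll\LL\,T^{-1-2\eta}(1+|s|)^2 .
\]
Moreover, since $r\le6$,
\begin{equation}\label{eq:Lbound}
\mathbf L(it,\chi)\ll\big(qV(1+|t|)\big)^{m\epsilon}\sum_{j=1}^r\big(1+|L(\hf+a_j+it,\ochi)|^6\big).
\end{equation}
Here any denominators are bounded using GRH \cite[Theorem 5.19]{IK}.

For each $s$ and $j$, translate $t$ by $\Im a_j$ and apply Lemma \ref{lem:mean}. The translation multiplies the coefficients of $\CC$ by numbers of modulus $1$, and enlarges the range of $t$ by a factor $O(V)$. The integral over $s$ converges because of the decay of $\Psi$. So the block contributes
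\begin{align*}
&\ll V^{O(1)}\frac{\LL}{Q^{1/2}KT}\Big(\frac D{KT}\Big)^{2\eta}(KT)^{3/2+O(1/\LL)}(K+Q)^{1/2}\LL^{10}\|c\|\\
&=V^{O(1)}\LL^{11}\|c\|\,\Theta(K,T),
\end{align*}
where
\[
\Theta(K,T)=\Big(\frac D{KT}\Big)^{2\eta}(KT)^{1/2+O(1/\LL)}\Big(1+\frac KQ\Big)^{1/2}.
\]

Fix $K$. If $KT\le D$, then $\Theta\ll D^{1/2}(KT/D)^{1/10}$, and the sum over these $T$ is $O(D^{1/2})$. If $KT>D$, then $\Theta\ll D(KT)^{-1/2}T^{O(1/\LL)}(1+K/Q)^{1/2}$. The sum over these $T$ is
\[
\ll D(D+K)^{-1/2}(1+K/Q)^{1/2}\le D^{1/2},
\]
because $D\le Q$. There are $O(\LL)$ values of $K$, and \eqref{eq:goal} follows.

If $m\ge1$, the only change is the factor $(KTV)^{m\epsilon}$ from \eqref{eq:Lbound}. The sums over $T$ still converge geometrically, and we lose a factor $(QV)^{O(\epsilon)}$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $\alpha_j\ll1/\LL$ we have $|G_N(\alpha_j)|\asymp1$, so it suffices to bound $\Delta_N^+$. By Lemma \ref{lem:sym} and Cauchy's formula, the maximum of $|\Delta_N^+|^2$ over $|\alpha_j|\le C/\LL$ is at most a constant times its mean over the torus
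\begin{equation}\label{eq:torus}
|\alpha_j|=(C+j)/\LL\qquad(1\le j\le r).
\end{equation}
We therefore fix $\alpha$ on this torus and bound $\sum_N|\Delta_N^+(\alpha)|^2$ uniformly. Note that $|\alpha_j\pm\alpha_{j'}|\ge1/\LL$ for $j\ne j'$. We shall use the identity
\begin{equation}\label{eq:prodG}
\prod_jG_N(a_j+s)=N^{rs/2}\,N^{(a_1+\dots+a_r)/2}\prod_j\frac{\Gamma(k/2+a_j+s)}{(2\pi)^{a_j+s}\,\Gamma(k/2)} .
\end{equation}
Under \eqref{eq:adm} the middle factor is $O(1)$ and independent of $s$. The last factor is independent of $N$, and is holomorphic and bounded on $1/5\le\Re s\le2$.

\emph{Even $r$.} Let $\beta=(-\alpha_1,\alpha_2,\dots,\alpha_r)$. Lemma \ref{lem:sym} gives $\Delta_N^+(\alpha)=\Delta_N^-(\beta)$. Since $r$ is even, it also gives $\Delta_N^-(\beta-s)=\Delta_N^-(-\beta+s)$. By \eqref{eq:afe},
\[
\Delta_N^+(\alpha)=\sum_{a=\pm\beta}\frac1{2\pi i}\int_{(1/5)}\Delta_N^-(a+s)\,e^{s^2}\frac{ds}s .
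\]
The vectors $a$ satisfy \eqref{eq:adm} with a larger $C$. By \eqref{eq:prodG}, each integral is a bounded multiple of an integral $I_N$ with $\kappa=r/2$. Proposition \ref{prop:ms} now gives the result, as $1-2(3-r/2)/5=(r-1)/5$.

\emph{Odd $r$.} Let $\beta_-=(\alpha_1,\dots,\alpha_{r-1})$, $\beta_+=(-\alpha_1,\alpha_2,\dots,\alpha_{r-1})$ and $\rho=(2C+12)/\LL$. Applying \eqref{eq:afe} in the last variable and then Lemma \ref{lem:sym}, we get
\[
\Delta_N^+(\alpha)=\sum_\pm\frac1{2\pi i}\int_{(1/5+\rho)}\Delta_N^-(\beta_\pm,\pm\alpha_r+s')\,e^{s'^2}\frac{ds'}{s'} .
\]
As $r-1$ is even, we may treat the first $r-1$ variables as before. Then substitute $s'=s+\rho+iv$. This writes $\Delta_N^+(\alpha)$ as a sum of four terms
\[
\frac1{2\pi}\int_{-\infty}^\infty\frac1{2\pi i}\int_{(1/5)}\Delta_N^-(a+s)\frac{e^{s^2+(s+\rho+iv)^2}}{s(s+\rho+iv)}\,ds\,dv,
\]
where $a=(\varsigma\beta_\pm,\ \pm\alpha_r+\rho+iv)$ and $\varsigma\in\{1,-1\}$. By the choice of $\rho$, these vectors satisfy \eqref{eq:adm} with a larger $C$, and $V\ll1+|v|$. On $1/5\le\Re s\le2$ the fraction is $O(e^{-|\Im s|-|v|})$. So the inner integral is $O(e^{-|v|})$ times an integral $I_N$ with $\kappa=r/2$. Minkowski's inequality and Proposition \ref{prop:ms} finish the proof.
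\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:moments} and \ref{cor:weyl}]
By Theorem \ref{thm:main}, the number of primes $N\sim Q$ for which the $r$-th moment differs from $P_r(\log N)$ by more than $Y$ is $O(Q^{(r-1)/5}\LL^{24}Y^{-2})$. Corollary \ref{cor:moments} follows on taking $Y=\LL^{25/2+\epsilon}$ for $r=6$ and $Y=Q^{-1/10+\epsilon}$ for $r=5$.

Now take $r=6$ and $Y=\LL^{15}$. Outside a set of $O(Q\LL^{-6})$ primes the sixth moment is $O(\LL^{15})$. Its terms are non-negative, since $L(\hf,f)$ is real. By \eqref{eq:weights}, each $f$ then satisfies $L(\hf,f)^6\ll N\LL^{18}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ratios}]
By Cauchy's formula it suffices to bound $\sum_N|\Delta_N^+(\alpha;\gamma)|^2$ uniformly for $\alpha$ on the torus \eqref{eq:torus} and for $\delta/2\le\Re\gamma_l\le1/2$, $|\Im\gamma_l|\le C+1$. The residue theorem gives
\[
\Delta_N^+(\alpha;\gamma)=\frac1{2\pi i}\bigg(\int_{(1/5)}-\int_{(-\delta/4)}\bigg)\Delta_N^+(\alpha;\gamma+z)N^{z/4}e^{z^2}\frac{dz}z .
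\]

On the second line $\Re(\gamma_l+z)\ge\delta/4$. There GRH gives $R_N\ll(N(1+|z|))^\epsilon$; see \cite[Theorem 5.19 and Corollary 5.20]{IK}. Also $M_N\ll\LL^{10}$ by \eqref{eq:Z}. The second integral is thus $O(N^{-\delta/16+\epsilon})$, and its squares sum to $O(Q^{1-\delta/8+2\epsilon})$.

On the first line, transform the numerator variables exactly as in the proof of Theorem \ref{thm:main}, and substitute $z=s+iv'$. The denominator shifts become $b+s$ with $b=\gamma+iv'$, and $N^{z/4}=N^{s/4}N^{iv'/4}$. The integral over $s$ is now $O(e^{-|v|-|v'|})$ times an integral $I_N$ with
\[
\kappa=r/2+1/4\le11/4,\qquad V\ll1+|v|+|v'|.
\]
(The variable $v$ is absent if $r$ is even.) By Minkowski's inequality and Proposition \ref{prop:ms}, the squares of this part sum to $O(Q^{9/10+\epsilon})$. Both bounds are $O(Q^{1-\delta/9})$ for small $\epsilon$.
\end{proof}

\appendix

\section{The Petersson formula with the sign inserted}

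\begin{lem}\label{lem:pet}
For $(n,N)=1$ we have
\[
\sum_{f\in H_k^*(N)}\omega_f\epsilon_f\lambda_f(n)=\KK_N(n)+\sum_{f\in H_k^*(1)}\rho_f(N)\lambda_f(n),
\]
where $\rho_f(N)\ll N^{-3/2}$ is independent of $n$ and
\begin{equation}\label{eq:K}
\KK_N(n)=\frac{2\pi}{\sqrt N}\sum_{(c,N)=1}\frac{S(n,\overline N;c)}c\,J_{k-1}\Big(\frac{4\pi\sqrt n}{c\sqrt N}\Big).
\end{equation}
\end{lem}

\begin{proof}
Apply the Petersson formula \cite[Proposition 2.1]{ILS} with indices $Nn$ and $1$. It says that $\sum_{f\in H_k^*(N)}\omega_f\lambda_f(N)\lambda_f(n)$ plus the contribution of the oldforms equals
\[
2\pi i^k\sum_{c\ge1}\frac{S(Nn,1;Nc)}{Nc}\,J_{k-1}\Big(\frac{4\pi\sqrt{Nn}}{Nc}\Big).
\]
The Kloosterman sum vanishes if $N\mid c$. Otherwise it equals $S(0,\overline c;N)S(n,\overline N;c)=-S(n,\overline N;c)$.

The oldforms are the orthogonal sum, over $f\in H_k^*(1)$, of the planes spanned by $f(z)$ and $N^{k/2}f(Nz)$. By \cite[Lemma 2.4]{ILS}, this pair has Gram matrix
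\[
(N+1)(f,f)_1\begin{pmatrix}1&y\\y&1\end{pmatrix},\qquad y=\frac{\lambda_f(N)\sqrt N}{N+1}.
\]
The normalized Fourier coefficients of the pair are $(1,0)$ at $1$ and $\lambda_f(n)(\lambda_f(N),\sqrt N)$ at $Nn$. With $\omega_f$ the weight at level $1$, the plane therefore contributes
\[
\frac{\omega_f}{N+1}\cdot\frac{\lambda_f(N)-y\sqrt N}{1-y^2}\,\lambda_f(n)=\frac{\omega_f\lambda_f(N)}{(N+1)^2-N\lambda_f(N)^2}\,\lambda_f(n).
\]
The coefficient of $\lambda_f(n)$ is $O(N^{-2})$. Now multiply through by $-i^k\sqrt N$ and use \eqref{eq:fe}.
\end{proof}

\section{A mean value estimate}

We use the hybrid large sieve: if $K,T\ge1$ and $\sum|b_n|<\infty$, then
\begin{equation}\label{eq:ls}
\sum_{q\le K}\frac q{\varphi(q)}\ \sumstar_{\chi\bmod q}\int_{-T}^T\Big|\sum_{n\ge1}b_n\ochi(n)n^{-it}\Big|^2dt\ll\sum_{n\ge1}(n+K^2T)|b_n|^2 .
\end{equation}
This is Gallagher's lemma \cite[Theorem 1]{Ga} combined with the multiplicative large sieve \cite[Theorem 7.13]{IK}.

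\begin{lem}\label{lem:mean}
Let $K,T\ge1$, let $a$ be real with $|a|\le C/\LL$, and let $\CC(\chi,t)=\sum_{N\sim Q}c_N\chi(N)N^{it}$. Then
\begin{multline*}
\sum_{q\le K}\frac q{\varphi(q)}\ \sumstar_{\chi\bmod q}\int_{-T}^T\big(|\CC(\chi,t)|+\|c\|\big)\big(1+|L(\hf+a+it,\ochi)|^6\big)\,dt\\
\ll(KT)^{3/2+O(1/\LL)}(K+Q)^{1/2}\LL^{10}\,\|c\| .
\end{multline*}
\end{lem}

\begin{proof}
By dyadic subdivision we may restrict to $q\asymp K$ and $1+|t|\asymp T$. Write $\|\cdot\|_*$ for the $L^2$ norm in $(q,\chi,t)$ over this range, with the weights above. Put $s=1/2+a+it$ and $L=L(s,\ochi)$. Let $j\in\{2,4\}$ and $Y=(KT)^{j/2}$.

The approximate functional equation \cite[Theorem 5.3]{IK} gives
\[
L^j=\sum_n\frac{d_j(n)\ochi(n)}{n^s}\mathcal V_s\Big(\frac n{q^{j/2}}\Big)+\varepsilon\sum_n\frac{d_j(n)\chi(n)}{n^{1-s}}\mathcal V_{1-s}\Big(\frac n{q^{j/2}}\Big)+O(1).
\]
Here $\varepsilon\ll Y^{O(1/\LL)}$, the term $O(1)$ occurs only for $q=1$, and
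\[
\mathcal V_s(y)=\frac1{2\pi i}\int_{(1)}y^{-w}e^{w^2}\frac{\Gamma_j(s+w)}{\Gamma_j(s)}\frac{dw}w,
\]
with $\Gamma_j$ the gamma factor of $L^j$. For $-1/4\le\Re w\le1$, Stirling's formula bounds the quotient of gamma factors by $O(T^{j\Re w/2}e^{O(|w|)})$.

For $n\le Y$ move the contour to $\Re w=-1/4$, collecting the residue $1$. For $n>Y$ leave it in place. Take complex conjugates in the second sum. This shows that
\[
1+|L|^j\ll\int\Big|\sum_nb_n(v)\ochi(n)n^{-it}\Big|\,d\nu(v),
\]
where $\nu$ is a measure of total mass $O(1)$ on a set of parameters $v$. Neither $\nu$ nor the $b_n(v)$ depend on $q,\chi,t$, and
\[
b_n(v)\ll Y^{O(1/\LL)}\frac{d_j(n)}{\sqrt n}\min\Big(1,\Big(\frac Yn\Big)^{3/4}\Big).
\]
We have $\sum_{n\le x}d_j(n)^2\ll x(\log2x)^{j^2-1}$ and $\log2Y\ll\LL Y^{1/\LL}$. Hence
\begin{equation}\label{eq:bn}
\sum_n|b_n(v)|^2\,n^{1/\LL}\Big(1+\frac nY\Big)\ll Y^{O(1/\LL)}\LL^{j^2}.
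\end{equation}

For $j=4$, Minkowski's inequality, \eqref{eq:ls} and \eqref{eq:bn} give
\begin{equation}\label{eq:eighth}
\big\|1+|L|^4\big\|_*^2\ll(KT)^{2+O(1/\LL)}\LL^{16}.
\end{equation}
For $j=2$, multiply each series by $\overline{\CC(\chi,t)}$. The product has the form required in \eqref{eq:ls}, with coefficients $\sum_{Nn=\ell}\overline{c_N}\,b_n(v)$. The integer $\ell=Nn$ has at most $\log\ell/\LL\ll n^{1/\LL}$ prime factors exceeding $Q$. By Cauchy's inequality the right side of \eqref{eq:ls} is then
\[
\ll\sum_{N,n}|c_N|^2|b_n(v)|^2\,n^{1/\LL}(Qn+K^2T).
\]
The same bound holds if $\overline{\CC}$ is replaced by the constant $\|c\|$. So by \eqref{eq:bn},
\begin{equation}\label{eq:mixed}
\big\|(|\CC|+\|c\|)(1+|L|^2)\big\|_*^2\ll(KT)^{1+O(1/\LL)}(K+Q)\LL^4\|c\|^2 .
\end{equation}
Since $1+|L|^6\le(1+|L|^2)(1+|L|^4)$, the lemma follows from \eqref{eq:eighth}, \eqref{eq:mixed} and the Cauchy--Schwarz inequality.
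\end{proof}

\end{document}
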